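\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\He}{\mathbb H}
\newcommand{\G}{\mathbb G}
\newcommand{\cB}{\mathcal B}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}

\title[Dimension of harmonic measure in the Heisenberg group]{Failure of the Jones--Wolff theorem and dimension drop for harmonic measure in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hausdorff dimension of harmonic measure for the sub-Laplacian of the first Heisenberg group, where smooth surfaces have dimension $3$. We construct arbitrarily flat domains whose harmonic measure has dimension strictly larger than $3$. Together with the theorems of Jones and Wolff in Euclidean space, this decides in which Carnot groups harmonic measure always has codimension at least one: only in $\R$ and $\R^2$. We also construct intrinsic Lipschitz graphs, with arbitrarily small constant, whose harmonic measure is carried by a set of dimension strictly smaller than $3$.
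\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper has two parts. In the first, we show that harmonic measure in the first Heisenberg group can have larger dimension than a smooth surface. In the second, we show that it can have smaller dimension, even on an intrinsic Lipschitz graph.

Let $\He$ be $\R^3$ with the product $(x,y,z)\cdot(x',y',z')=(x+x',y+y',z+z'+yx')$. We work with the left-invariant operators
\[
X:=\partial_x+y\partial_z,\qquad Y:=\partial_y,\qquad \nabla:=(X,Y),\qquad \Delta:=X^2+Y^2 .
\]
Balls and Hausdorff dimension refer to the Carnot--Carath\'eodory distance $d$. Thus $\He$ has dimension $4$ and smooth surfaces have dimension $3$. If $\omega$ is the harmonic measure of a domain, $\dimH\omega$ is the least dimension of a Borel set carrying $\omega$. These notions make sense for a sub-Laplacian on any Carnot group $\G$. Writing $Q$ for the Hausdorff dimension of $\G$, we ask whether
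\begin{equation}\label{eqn:JW}
\dimH\omega\le Q-1\qquad\text{for every domain in }\G.
\end{equation}

In $\R^n$, the bound \eqref{eqn:JW} is known as \O ksendal's conjecture \cite{Oks81}. In \cite{Mak85}, Makarov proved that $\dimH\omega=1$ for simply connected planar domains, and in \cite{JonW88}, Jones and Wolff proved \eqref{eqn:JW} in $\R^2$. In \cite{Wol95}, Wolff disproved it in $\R^3$; see also \cite{LewVV05}. In \cite{Bou87}, Bourgain showed that $\dimH\omega\le n-b_n$ for some $b_n>0$. Effective values of $b_n$ are given in \cite{AlbBG26}, and values independent of $n$ in \cite{Gap26,Uni26}.

Wolff's example lifts to every Carnot group whose first layer has dimension at least three, because such a group has $\R^3$ as a quotient. This leaves the nonabelian groups with two generators, the basic one being $\He$. Their abelianization is $\R^2$, and lifts of planar domains do satisfy \eqref{eqn:JW}. As far as we know, this case has remained open. We settle it by means of domains which are flat in the sense of Reifenberg.

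\begin{defn}\label{defn:flat}
An open set $\Omega\subset\He$ is $\beta$-flat if, for every $p\in\partial\Omega$ and $r>0$, after a left translation sending $p$ to $0$ and a rotation we have
\[
B(0,r)\cap\{y>\beta r\}\subset\Omega,\qquad B(0,r)\cap\{y<-\beta r\}\cap\overline\Omega=\emptyset .
\]
\end{defn}

For every small $\beta>0$, Theorem~\ref{thm:excess} provides a $\beta$-flat domain in $\He$ with
\begin{equation}\label{eqn:intro:1}
\dimH\omega\ge 3+\frac{c\,\beta^2}{\log(1/\beta)},
\end{equation}
and in fact $\omega$ vanishes on every set of smaller dimension. It follows that \eqref{eqn:JW} holds if and only if $\G$ is $\R$ or $\R^2$ (Corollary~\ref{cor:carnot}).

The second part concerns the Heisenberg counterpart of Lipschitz graphs, introduced in \cite{FraSS06}.

\begin{defn}\label{defn:lip}
The graph $\{y=\psi(x,z)\}$ of a function $\psi:\R^2\to\R$ is intrinsic $L$-Lipschitz if, for any two of its points $p,p'$, the point $p^{-1}\cdot p'=(x,y,z)$ satisfies $|y|\le L(|x|+|z|^{1/2})$.
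\end{defn}

Such graphs are Ahlfors $3$-regular. On a Euclidean Lipschitz graph, harmonic measure is equivalent to surface measure \cite{Dah77}. In $\He$, absolute continuity was proved in \cite{CapGN02} for smooth domains with an outer ball condition. In \cite{OrpV20}, the authors solved the $L^2$ Dirichlet problem when $\psi$ does not depend on $z$, and asked about general intrinsic Lipschitz graphs. In \cite{ChoLY22}, building on the surfaces of \cite{NaoY22}, the authors found intrinsic Lipschitz graphs on which the Riesz transform is unbounded. We show that Dahlberg's theorem does not survive even at the level of dimension. For every small $L>0$, Theorem~\ref{thm:drop} provides a domain bounded by an intrinsic $L$-Lipschitz graph with
\begin{equation}\label{eqn:intro:2}
\dimH\omega\le 3-\frac{c\,L^2}{\log(1/L)}<3=\dimH\partial\Omega .
\end{equation}

Both constructions grow out of an example of Mayboroda and Pacati \cite[Section 9]{MayP26}. They consider, in $\R^3_+$, the drift generated by the potential $\Phi=\eps\sum_j e^{-q^jz}\cos(q^jx)$. This is a lacunary sum of harmonic modes, each of which dies out at a height comparable to its wavelength. The integral of $e^{-\Phi/2}$ against harmonic measure contracts by a factor $1-c\eps^2$ at every scale. Since the ratio of the scales is fixed, the dimension drops.

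We have no drift at our disposal, so we add the harmonic modes to a defining function $U$ of the domain, and $-\log|\nabla U|$ plays the part of $\Phi$. The modes have the form $\eps h(y)\cos(\xi x+z)$ with $h(0)=1$. To leading order, one of them changes the $\omega$-mean of $\log|\nabla U|$ by
\[
\frac{\eps^2}{4}\bigl(h'(0)^2-\xi^2\bigr).
\]
For the Euclidean modes $e^{-|\xi|y}\cos(\xi x)$ this quantity is zero. In $\He$ it takes both signs, and the two signs lead to \eqref{eqn:intro:1} and \eqref{eqn:intro:2}. The idea of iterating a boundary perturbation and reading the dimension from the mean of $\log|\nabla U|$ is Wolff's \cite{Wol95}. A nonzero term of second order also occurs for the $p$-Laplacian \cite{LewNV13}.

The second construction uses the observation, due to \cite{NaoY22}, that a wave in the $z$-direction of relative height $\eps$ changes the slope of a graph by only $\eps^2$. It is also related to the dimension drop for caloric measure in \cite{KauW88}, where there is no slope to control. In \cite{ChoLY22}, the slope is kept bounded by stopping the construction. This would not give \eqref{eqn:intro:2}, because stopping leaves smooth pieces of boundary. Instead, we reduce the amplitude as the slope approaches its bound, and we use asymmetric waves for which harmonic measure pushes the slope back towards zero. A drift inequality of Foster--Lyapunov type then shows that, on average with respect to $\omega$, waves of a fixed size occur at a positive proportion of the scales.

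\section{Outline of the paper}

Section~\ref{sec:prelim} fixes the notation and collects the estimates for harmonic measure that we need. In Section~\ref{sec:constr}, we construct the two domains by a common induction and show that their defining functions are almost harmonic. In Section~\ref{sec:wave}, we compute the distribution of harmonic measure on a single wave. We prove \eqref{eqn:intro:1} and its consequence for Carnot groups in Section~\ref{sec:excess}, and \eqref{eqn:intro:2} in Section~\ref{sec:drop}.

\section{Notation and preliminaries}\label{sec:prelim}

We adopt the following conventions.
\begin{itemize}
\item $B(p,r)$ is an open ball, and $sB(p,r):=B(p,sr)$.
\item For $P\in\Omega$, we write $\delta(P):=\dist(P,\partial\Omega)$.
\item $\nabla^2f$ is the matrix with entries $XXf$, $XYf$, $YXf$, $YYf$, measured in the Hilbert--Schmidt norm.
\item $\langle f\rangle$ is the mean of a $2\pi$-periodic function $f$.
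\item $C$, $c$, and the constants implicit in $O(\cdot)$ are positive and absolute, unless we say otherwise.
\end{itemize}

The dilations of $\He$ are the maps $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$. The rotations are those about the third axis in the coordinates $(x,y,z-xy/2)$. Left translations and rotations preserve $d$ and $\Delta$, and a rotation multiplies $Y-iX$ by a constant of modulus one. A similarity is a composition of maps of these three kinds. A ball of radius $r$ has volume $cr^4$, and $d(0,(x,y,z))$ is comparable to $|x|+|y|+|z|^{1/2}$. Moreover, $|f(p')-f(p)|\le r\sup_{B(p,r)}|\nabla f|$ for $p'\in B(p,r)$.

We use the basic potential theory of sub-Laplacians on Carnot groups with $Q\ge3$, for which we refer to \cite{BonLU07,CapG98}. The fundamental solution $\Gamma(p,p')$ of $-\Delta$ is comparable to $d(p,p')^{2-Q}$. Distributional solutions of $\Delta u=0$ are smooth. The maximum principle and the scale-invariant Harnack inequality hold. So does the weak Harnack inequality: the average over $B$ of a nonnegative superharmonic function in $2B$ is at most $C$ times its infimum over $B$.

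The harmonic measure $\omega^P$ of a domain $\Omega$ is the exit distribution of the diffusion generated by $\Delta$ and started at $P$. Its null sets do not depend on $P$. If $G^P$ is the Green function, extended by zero outside $\Omega$, then
\begin{equation}\label{eqn:riesz}
\int f\,d\omega^P=f(P)+\int G^P\Delta f,\qquad f\in C_c^\infty .
\end{equation}

\begin{lem}\label{lem:upper}
Let $\Omega$ be a domain in a Carnot group with $Q\ge3$, let $P\in\Omega$, and let $s$ be positive, continuous, and superharmonic in $\Omega$. Then, for $p\in\partial\Omega$ and $0<r<\delta(P)/4$,
\[
\omega^P(B(p,r))\le Cr^{Q-2}\sup_{B(p,2r)}G^P\le C'r^{Q-2}\sup_{\Omega\cap B(p,2r)}s,
\]
where $C$ depends only on the group and $C'$ does not depend on $p$ or $r$.
\end{lem}

\begin{proof}
For the first inequality, apply \eqref{eqn:riesz} to a cutoff function. For the second, choose $K$ with $\Gamma(P,\cdot)\le Ks$ on $\partial B(P,\delta(P)/2)$. The maximum principle, applied to the Green functions of an exhaustion of $\Omega$, gives $G^P\le Ks$ outside that ball.
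\end{proof}

In $\He$ we fix the pole $(0,y_0,0)$, where $y_0$ is a large absolute constant, and we drop it from the notation. The next lemma goes back to \cite{CafFMS81,JerK82}, and to \cite{CapG98} for sub-Laplacians in bounded domains. Our domains are unbounded, so we recall the argument.

\begin{lem}\label{lem:doubling}
There is $\beta_0>0$ such that every $\beta_0$-flat open set $\Omega$ with $\{y>1\}\subset\Omega\subset\{y>-1\}$ is connected and has the following properties, for all $p\in\partial\Omega$ and $0<r\le1$. If $u\ge0$ is continuous and subharmonic in $B(p,2r)$ and vanishes outside $\Omega$, then the measure $\Delta u$ satisfies
\begin{equation}\label{eqn:lower}
r^2\sup_{B(p,r)}u\le C\,(\Delta u)(B(p,2r)).
\end{equation}
Moreover,
\begin{equation}\label{eqn:doubling}
r^2\sup_{B(p,2r)}G+\omega(B(p,2r))\le C\,\omega(B(p,r)).
\end{equation}
\end{lem}

\begin{proof}
By flatness, $B(p,r)\setminus\Omega$ has volume at least $cr^4$. Let $\nu$ be the restriction of $\Delta u$ to $B(p,2r)$, which we may assume finite. The function $u+\int\Gamma(\cdot,p')\,d\nu(p')$ agrees a.e.\ in $B(p,2r)$ with a nonnegative harmonic function. Its average over $B(p,r)\setminus\Omega$ is at most $Cr^{-2}\nu(B(p,2r))$. Hence Harnack's inequality gives \eqref{eqn:lower}.

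The same volume bound shows that all boundary points are regular, so $G$ is continuous and subharmonic away from the pole. By iteration of the weak Harnack inequality for $\sup G-G$, it also gives $\alpha>0$ such that
\begin{equation}\label{eqn:holder}
\sup_{B(p,\rho)}G\le C(\rho/r)^\alpha\sup_{B(p,r)}G,\qquad p\in\partial\Omega,\quad 0<\rho<r\le 8.
\end{equation}

Let $P\in\Omega$ and $\rho=\delta(P)$. Use the coordinates of Definition~\ref{defn:flat} at a nearest boundary point and at scale $10\rho$. Since $B(P,\rho)\subset\Omega$, we have $y(P)\ge\rho-10\beta_0\rho$. Therefore the segment from $P$ to $P^+:=P\cdot(0,2\rho,0)$ stays at distance at least $\rho/2$ from $\partial\Omega$, and $2\rho\le\delta(P^+)\le3\rho$. Iterating $P\mapsto P^+$ we reach $\{y>1\}$, so $\Omega$ is connected.

Now fix $p\in\partial\Omega$, set $M(r):=\sup_{B(p,r)}G$, and let $r\le2$. From $P\in\Omega\cap B(p,4r)$, at most $1+\log_2^+(r/\delta(P))$ iterations lead to a point $P^*\in B(p,8r)$ with $\delta(P^*)\ge r$. Let $K$ be so large that $\overline{B(0,8)}\cap\{y\ge1/2\}$ lies in one component of $B(0,K)\cap\{y>1/4\}$, and assume $K\ge10$ and $K\beta_0\le1/4$. Flatness at scale $Kr$ and Harnack's inequality give $G(P^*)\le CM(r)$. Hence, for an absolute $b>0$,
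\[
G(P)\le C(r/\delta(P))^bM(r),\qquad P\in\Omega\cap B(p,4r).
\]
Let $P_1$ maximize $(4r-d(p,\cdot))^bG$ on $\overline{B(p,4r)}$, and set $\rho_1:=4r-d(p,P_1)$. Then $G\le2^bG(P_1)$ on $B(P_1,\rho_1/2)$, so \eqref{eqn:holder} forces $\delta(P_1)\ge c\rho_1$. Thus $\rho_1^bG(P_1)\le Cr^bM(r)$, and so $M(2r)\le CM(r)$. Combining this with Lemma~\ref{lem:upper} and with \eqref{eqn:lower} for $u=G$, we obtain \eqref{eqn:doubling}.
\end{proof}

\section{Construction of the domains}\label{sec:constr}

We begin with the harmonic modes. Fix $\xi\in\R$ and set $t:=\xi x+z$. Since $Xt=\xi+y$ and $Yt=0$, the function $h(y)e^{int}$ is harmonic exactly when
\[
h''=n^2(\xi+y)^2h .
\]
For an integer $n\ne0$, let $h_n$ be the solution which is bounded at $+\infty$ and has $h_n(0)=1$. It is a parabolic cylinder function, and it decays at $+\infty$, with all its derivatives, faster than any exponential. We have $h_{-n}=h_n$ and, by the Dirichlet principle,
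\begin{equation}\label{eqn:an}
a_n:=-h_n'(0)=\min_{g(0)=1}\int_0^\infty\bigl(g'^2+n^2(\xi+y)^2g^2\bigr)\,dy>0 .
\end{equation}
We multiply $h_n$ by a fixed smooth function equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$, and keep the same name. For a real trigonometric polynomial $\phi=\sum_{n\ne0}c_ne^{int}$, we set
\[
H(y,t):=\sum c_nh_n(y)e^{int},\qquad \Lambda\phi:=\sum a_nc_ne^{int}.
\]
Then, with $C$ depending on $\xi$ and $\phi$,
\begin{gather}
\Delta H=0\ \text{ in }\{y>-1\},\qquad |H|+|\nabla H|+|\nabla^2H|\le Ce^{-|y|}\ \text{ in }\He,\label{eqn:H}\\
H=\phi,\qquad H_y=-\Lambda\phi,\qquad H_{yy}=-\xi^2\phi''\qquad\text{at }y=0.\label{eqn:H:0}
\end{gather}

Let $\eps_0>0$ be small. The amplitude $\eps(\theta)$ and the profile $\phi$ of a wave will depend on the angle $\theta$ of the surface on which it is placed. We use one of two rules.

\smallskip
\noindent\textbf{Case I.} Here $\xi=-3/2$, $\eps(\theta)=\eps_0$, and $\phi=\cos t$.

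\smallskip
\noindent\textbf{Case II.} Here $\xi=0$. We set $\theta_0:=A\eps_0\le1$, where $A\ge1$ is an absolute constant to be fixed in Section~\ref{sec:drop}. Until then, no constant depends on $A$. For $|\theta|<\theta_0$ we set
\[
m(\theta):=1-\theta^2/\theta_0^2,\qquad \eps(\theta):=\eps_0\,m(\theta)^2,\qquad \phi:=\cos t+\tau\sin2t,
\]
where $\tau=1$ if $\theta\ge0$ and $\tau=-1$ otherwise.
\smallskip

Let $r_k:=2^{-k}$. We construct smooth functions $U_k$ on $\He$, starting from $U_0:=y$, and families $\cB_k$ of balls of radius $r_k$. Each ball $B=B(p_B,r_B)$ in these families has an amplitude $\eps_B$. We write
\begin{gather*}
\Sigma_k:=\{U_k=0\},\qquad \zeta_k:=YU_k-iXU_k,\qquad \theta_k:=\operatorname{Arg}\zeta_k,\\
\ell_k(p):=\min\Bigl\{\eps_0^8,\ \inf_{B\in\cB_0\cup\dots\cup\cB_{k-1}}\bigl(\eps_B^{12}r_B+\tfrac1{10}\dist(p,B)\bigr)\Bigr\}.
\end{gather*}
Thus $|\zeta_k|=|\nabla U_k|$. The number $\ell_k(p)$ is the largest radius that we allow for a new ball centered at $p$. The induction hypothesis is the following.

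\begin{itemize}
\item[$(\mathrm P_k)$] For every $p\in\Sigma_k$ we have $\zeta_k(p)\neq0$ and, in Case II, $|\theta_k(p)|<\theta_0$. Moreover, with $\eps=\eps(\theta_k(p))$ and $\ell=\ell_k(p)$,
\[
\ell\le\eps^8,\qquad |\nabla^2U_k|\le\eps^8|\zeta_k(p)|/\ell\quad\text{in }B(p,3\ell).
\]
\end{itemize}

Clearly $(\mathrm P_0)$ holds. Assume $(\mathrm P_k)$. Choose a maximal $10r_k$-separated subset of $\{p\in\Sigma_k:\ell_k(p)\ge r_k\}$, and let $\cB_k$ consist of the balls of radius $r_k$ centered at its points. For $B\in\cB_k$, set $\theta_B:=\theta_k(p_B)$. Let $\eps_B$, $\phi$, $H$ and, in Case II, $m_B$ and $\tau_B$ be the objects that the rule assigns to $\theta_B$. By $(\mathrm P_k)$,
\begin{equation}\label{eqn:r:eps}
r_B\le\eps_B^8 .
\end{equation}
In particular, $\ell_{k+1}$ is positive.

When $B$ is fixed, we write
\[
\eps:=\eps_B,\qquad \lambda:=\eps^4r_B,\qquad R:=\eps^{-4}.
\]
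The \emph{chart of $B$} is the similarity $T$ of ratio $\lambda$, with $T(0)=p_B$, for which the functions
\[
\widehat U_j:=\frac{U_j\circ T}{\lambda|\zeta_k(p_B)|}
\]
satisfy $\nabla\widehat U_k(0)=(0,1)$. In the chart, $B$ becomes $B(0,R)$, and $(Y-iX)\widehat U_j=(\zeta_j\circ T)/\zeta_k(p_B)$. We often omit $T$ from the notation. Integrating $(\mathrm P_k)$ twice, we get
\begin{equation}\label{eqn:chart}
|\nabla^2\widehat U_k|\le\eps^{12},\quad |\nabla\widehat U_k-(0,1)|\le C\eps^8,\quad |\widehat U_k-y|\le C\eps^4\quad\text{in }B(0,3R).
\end{equation}

Fix once and for all a smooth function with values in $[0,1]$, supported in $B(0,1/2)$ and equal to $1$ on $B(0,1/4)$. Let $\chi$ be its dilate by the factor $R$, so that $|\nabla^j\chi|\le CR^{-j}$ for $j=1,2$. We set $U_{k+1}:=U_k$ outside the balls of $\cB_k$, and
\begin{equation}\label{eqn:step}
\widehat U_{k+1}:=\widehat U_k-\eps\chi H
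\end{equation}
in the chart of each $B\in\cB_k$. The balls $3B$ are disjoint, so \eqref{eqn:step} holds in all of $B(0,3R)$.

\begin{lem}\label{lem:expansion}
Assume $(\mathrm P_k)$, and let $B\in\cB_k$. In the chart of $B$, consider a point of $B(0,3R)$ where $|\widehat U_{k+1}|\le\eps^4$, and set $\kappa:=\eps\chi$. At this point,
\begin{align}
y&=\kappa\phi-\kappa^2\phi\Lambda\phi+O(\eps^3),\label{eqn:y}\\
|\zeta_{k+1}/\zeta_k|&=1+\kappa\Lambda\phi+\kappa^2\xi^2\bigl(\phi\phi''+\tfrac12\phi'^2\bigr)+O(\eps^3).\label{eqn:modulus}
\end{align}
In Case II, we also have $\theta_k=\theta_B+O(\eps^8)$ and
\begin{equation}\label{eqn:angle}
\theta_{k+1}-\theta_k=\kappa^2\phi\phi'-\kappa^3(\phi^2\Lambda\phi)'+O(\eps^4).
\end{equation}
Moreover, $m\ge\frac34m_B$ on the smallest interval containing $\theta_B$, $\theta_k$, and $\theta_{k+1}$.
\end{lem}

\begin{proof}
By \eqref{eqn:H}, \eqref{eqn:chart}, and \eqref{eqn:step},
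\[
y=\kappa H+O(\eps^4),\qquad
\zeta_{k+1}/\zeta_k=1-\kappa H_y+i\kappa(\xi+y)H_t+O(\eps^4).
\]
The first identity gives $y=O(\eps)$, and then \eqref{eqn:y} by \eqref{eqn:H:0}. Consequently,
\begin{align*}
1-\kappa H_y&=1+\kappa\Lambda\phi+\kappa^2\xi^2\phi\phi''+O(\eps^3),\\
\kappa(\xi+y)H_t&=\kappa\xi\phi'+O(\eps^2),
\end{align*}
which proves \eqref{eqn:modulus}. If $\xi=0$, the argument of $\zeta_{k+1}/\zeta_k$ equals, up to $O(\eps^4)$,
\[
\frac{\kappa yH_t}{1-\kappa H_y}
=\kappa^2\phi\,(1-\kappa\Lambda\phi)^2\,(\phi'-\kappa\phi\Lambda\phi')+O(\eps^4).
\]
This is \eqref{eqn:angle}. The estimate for $\theta_k$ follows from \eqref{eqn:chart}. Finally, if $|\theta-\theta_B|\le C\eps^2$, then
\[
|m(\theta)-m_B|\le C\eps^2/\theta_0\le C\eps_0m_B^4\le m_B/4 .\qedhere
\]
\end{proof}

\begin{lem}
$(\mathrm P_k)$ implies $(\mathrm P_{k+1})$.
\end{lem}

\begin{proof}
Let $p\in\Sigma_{k+1}$ and $\ell:=\ell_{k+1}(p)\le\ell_k(p)$. If $B(p,3\ell)$ meets no ball of $\cB_k$, then $U_{k+1}=U_k$ there, and the claim follows from $(\mathrm P_k)$.

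Suppose that it meets $B\in\cB_k$, and let $\eps=\eps_B$. Then $\ell\le\eps^{12}r_B+3\ell/10$, so $\ell\le2\eps^{12}r_B$ and $B(p,3\ell)\subset2B$. By \eqref{eqn:chart} and \eqref{eqn:step}, we have $|\zeta_{k+1}(p)|\ge|\zeta_k(p_B)|/2$ and, in $2B$,
\[
|\nabla^2U_{k+1}|\le C\eps|\zeta_k(p_B)|/\lambda\le C\eps^9|\zeta_{k+1}(p)|/\ell .
\]
By Lemma~\ref{lem:expansion}, we have $|\theta_{k+1}(p)|<\theta_0$ in Case II, and $\eps(\theta_{k+1}(p))\ge\eps/2$ in both cases. Since $\eps\le\eps_0$ is small, the two inequalities in $(\mathrm P_{k+1})$ follow.
\end{proof}

The induction is now complete, and we pass to the limit.

\begin{lem}\label{lem:limit}
The functions $U_k$ converge uniformly to a function $U$. The set $\Omega:=\{U>0\}$ is a $C\eps_0$-flat domain, with $\partial\Omega=\{U=0\}$ and $\{y>1\}\subset\Omega\subset\{y>-1\}$. Moreover, the following hold.
\begin{enumerate}
\item[(i)] For all $p\in\He$ and $k\ge0$,
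\[
|\zeta_{k+1}(p)-\zeta_k(p)|+\sup_{B(p,r_k)}|\zeta_k-\zeta_k(p)|\le C\eps_0|\zeta_k(p)|.
\]
\item[(ii)] If $p=(x,y,z)\in\partial\Omega$ and $p'=(x',y',z')\in B(p,r_k)$, then
\[
\bigl|U(p')-\nabla U_k(p)\cdot(x'-x,y'-y)\bigr|\le C\eps_0r_k|\zeta_k(p)|.
\]
The same holds with $U_k(p')$ in place of $U(p')$.
\item[(iii)] If $B\in\cB_k$ meets $B'\in\cB_j$, with $j>k$, then $r_{B'}\le2\eps_B^{12}r_B$. In the chart of $B$, the function $\widehat U:=\lim_j\widehat U_j$ satisfies
\[
|\widehat U-\widehat U_{k+1}|\le\eps_B^4,\qquad|\widehat U-y|\le C\eps_B\qquad\text{in }B(0,R).
\]
\item[(iv)] If $r_k\le\eps_0^8$, then $\partial\Omega$ is covered by the balls $11B$ with $B\in\bigcup_j\cB_j$ and $\eps_B^{12}r_B<r_k\le r_B$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eqn:chart} and \eqref{eqn:step}, at every point we have $|\zeta_{k+1}-\zeta_k|\le C\eps_0|\zeta_k|$ and $|U_{k+1}-U_k|\le C\eps_0r_k|\zeta_k|$. Hence $U_k$ converges uniformly, and
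\begin{equation}\label{eqn:tail}
\bigl|\log|\zeta_k|\bigr|\le C\eps_0k,\qquad |U-U_k|\le C\eps_0r_k|\zeta_k| .
\end{equation}

If no ball of generation less than $k$ meets $B(p,r_k)$, then $\zeta_k=1$ there. Otherwise, let $B\in\cB_j$ be such a ball with $j<k$ maximal. Then $B(p,r_k)\subset2B$, and $\zeta_k=\zeta_{j+1}=(1+O(\eps_0))\zeta_j(p_B)$ in $B(p,r_k)$. This proves (i).

By (i) and \eqref{eqn:tail}, the estimates in (ii) hold at every zero $p$ of $U$. They show that $\partial\Omega=\{U=0\}$, and they give flatness at scales $r\le1$. Flatness at larger scales and the two inclusions follow from $|U-y|\le C\eps_0$. Connectedness follows from Lemma~\ref{lem:doubling}.

In (iii) we have $r_{B'}\le\ell_j(p_{B'})\le\eps_B^{12}r_B+r_{B'}/10$, which gives the first claim. Therefore $U_j=U_{k+1}$ in $B$, where $j$ is the first index with $r_j\le2\eps_B^{12}r_B$. By \eqref{eqn:tail} for this index, $|\widehat U-\widehat U_{k+1}|\le C\eps_B^8\le\eps_B^4$. The last claim follows from \eqref{eqn:chart} and \eqref{eqn:step}.

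Finally, let $p\in\partial\Omega$. By (ii), $U_k$ changes sign in $B(p,r_k)$, so this ball contains a point $p'\in\Sigma_k$. If $\ell_k(p')\ge r_k$, then by maximality $p\in11B$ for some $B\in\cB_k$. Otherwise $\ell_k(p')<r_k\le\eps_0^8$, so a ball $B$ of an earlier generation satisfies $\eps_B^{12}r_B<r_k$ and $\dist(p',B)<10r_k$. Again $p\in11B$, and (iv) is proved.
\end{proof}

The modes are exactly harmonic, so only the cutoffs contribute to $\Delta U$. The resulting error is much smaller than $\eps_0^2$.

\begin{lem}\label{lem:almost}
Let $\eta:=\eps_0^4$. The function $U$ is smooth in $\Omega$ and satisfies $U|\Delta U|\le\eta|\nabla U|^2$ there. Consequently, $U^{1-\eta}$ is superharmonic in $\Omega$, and $\max(U,0)^{1+2\eta}$ is subharmonic in $\He$.
\end{lem}

\begin{proof}
On the balls of $\cB_k$ we have $|U|\le Cr_ke^{C\eps_0k}$, which tends to $0$. So a compact subset of $\Omega$ meets only finitely many balls, and $U$ is smooth in $\Omega$.

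Fix $P\in\Omega$. If $P$ lies in no ball, then $\Delta U(P)=0$. Otherwise, let $B_1,\dots,B_N$ be the balls containing $P$, of generations $k_1<\dots<k_N$. Let $u_i$ be the function subtracted in $B_i$, let $y_i$ be the $y$-coordinate of $P$ in the chart of $B_i$, and let $g_i:=|\zeta_{k_i}(p_{B_i})|$.

The value $\zeta_k(P)$ changes only at the generations $k_i$, each time by a factor $1+O(\eps_0)$. Hence $g_i\le2^{N-i+1}|\nabla U(P)|$. By Lemma~\ref{lem:limit}(iii), we have $y_i>-1$ and
\[
U(P)\le g_N\,\eps_{B_N}^4r_{B_N}(y_N+1)\le2g_Nr_{B_N}.
\]
By \eqref{eqn:H}, $|\Delta(\chi H)|\le CR^{-1}e^{-y}$ in $\{y>-1\}$. Since $\lambda R=r_B$, this gives
\[
|\Delta u_i(P)|\le C\eps_0\,g_i\,r_{B_i}^{-1}e^{-y_i}.
\]
We use the first bound on $U(P)$ for $i=N$, and the second one for $i<N$, where $r_{B_N}/r_{B_i}\le(2\eps_0^{12})^{N-i}$. We obtain, at $P$,
\[
U|\Delta U|\le C\Bigl(\eps_0^5+\sum_{i<N}(4\eps_0^{12})^{N-i}\Bigr)|\nabla U|^2\le\eta|\nabla U|^2 .
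\]
The last assertions follow from $\Delta U^a=aU^{a-2}\bigl(U\Delta U+(a-1)|\nabla U|^2\bigr)$, because a continuous nonnegative function which is subharmonic where it is positive is subharmonic.
\end{proof}

\section{Harmonic measure on a single wave}\label{sec:wave}

From now on, $\omega$ and $G$ belong to the domain $\Omega$ of Lemma~\ref{lem:limit}. In this section we fix $B\in\cB_k$ and work in its chart.

By Lemma~\ref{lem:limit}(iii), Lemma~\ref{lem:expansion} applies at every point of $\partial\Omega\cap B$. Also by Lemma~\ref{lem:limit}(iii), the center $p_B$ lies within distance $\lambda$ of $\partial\Omega$. Hence \eqref{eqn:doubling} gives
\begin{equation}\label{eqn:ball}
r_B^2\sup_BG+\omega(11B)\le C\omega(\tfrac14B)\le C\int\chi^j\,d\omega,\qquad j\ge1 .
\end{equation}

\begin{lem}\label{lem:average}
Let $f$ be a trigonometric polynomial and let $j\ge1$ be an integer. Then
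\[
\int\chi^jf(t)\,d\omega=\langle f\rangle\int\chi^j\,d\omega+\eps\langle f\Lambda\phi\rangle\int\chi^{j+1}\,d\omega+O(\eps^2)\,\omega(B),
\]
where the implicit constant depends only on $f$ and $j$.
\end{lem}

\begin{proof}
Set $\widehat G:=\lambda^2G\circ T$. By \eqref{eqn:riesz},
\begin{equation}\label{eqn:riesz:chart}
\int w\,d\omega=\int\widehat G\,\Delta w,\qquad w\in C^\infty_c(B(0,R)).
\end{equation}
In $B(0,R)$, both $\widehat G$ and $\omega$ vanish where $y\le-1$, and $\widehat G\le CR^{-2}\omega(B)$ by \eqref{eqn:ball}. The slices $\{y=\mathrm{const}\}$ of $B(0,R)$ have area at most $CR^3$. Therefore
\[
\int_{B(0,R)}\widehat Ge^{-y}\le CR\,\omega(B).
\]
Let $\widetilde\chi$ be a cutoff at scale $R$, supported in $B(0,R)$ and equal to $1$ on $B(0,R/2)$. Then $\Delta(\widetilde\chi e^{-y})=\widetilde\chi e^{-y}+O(R^{-1}e^{-y})$. Taking $w=\widetilde\chi e^{-y}$ in \eqref{eqn:riesz:chart}, we improve the last bound to
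\[
\int_{B(0,R/2)}\widehat Ge^{-y}\le C\omega(B).
\]

Now take $w=\chi^jh_n(y)e^{int}$ with $n\ne0$. Since $|\Delta w|\le C_{j,n}R^{-1}e^{-y}$ in $\{y>-1\}$, we get $\int w\,d\omega=O(\eps^4)\omega(B)$. On $\partial\Omega\cap B$ we have $h_n(y)=1-a_n\eps\chi\phi+O(\eps^2)$, by \eqref{eqn:y}. Thus
\[
\int\chi^je^{int}\,d\omega=a_n\eps\int\chi^{j+1}\phi\,e^{int}\,d\omega+O(\eps^2)\,\omega(B).
\]
In particular, the left-hand side is $O(\eps)\omega(B)$ for every $n\ne0$ and $j\ge1$. We may therefore replace $\phi\,e^{int}$ by its mean on the right-hand side. Since $a_n\langle\phi\,e^{int}\rangle=\langle e^{int}\Lambda\phi\rangle$, this proves the lemma for $f=e^{int}$. For constant $f$ it is trivial, and the general case follows by linearity.
\end{proof}

\begin{lem}\label{lem:drift}
Let $d\mu=\varphi\,d\omega$, where $\varphi$ is a positive continuous function with $|\varphi/\varphi(p_B)-1|\le\eps^4$ in $B$. In Case I,
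\begin{equation}\label{eqn:drift:1}
\int_B|\zeta_{k+1}/\zeta_k|^{1/2}\,d\mu\le(1-c\eps^2)\,\mu(B).
\end{equation}
In Case II,
\begin{align}
\int_B\log|\zeta_{k+1}/\zeta_k|\,d\mu&\ge c\eps^2\mu(B),\label{eqn:drift:2}\\
\tau_B\int_B(\theta_{k+1}-\theta_k)\,d\mu&\le-c\eps^3\mu(B).\label{eqn:drift:3}
\end{align}
\end{lem}

\begin{proof}
Replacing $\varphi$ by a constant produces errors $O(\eps^4)\mu(B)$, so we may assume that $\mu=\omega$.

In Case I, \eqref{eqn:modulus} gives, on $\partial\Omega\cap B$,
\[
|\zeta_{k+1}/\zeta_k|^{1/2}-1=\frac\kappa2\Lambda\phi+\kappa^2\Bigl(\frac{\xi^2}2\phi\phi''+\frac{\xi^2}4\phi'^2-\frac18(\Lambda\phi)^2\Bigr)+O(\eps^3).
\]
Here $\phi=\cos t$ and $\Lambda\phi=a_1\cos t$. By Lemma~\ref{lem:average}, the integral over $B$ is
\[
\eps^2\Bigl(\frac{a_1^2}4-\frac{\xi^2}4+\frac{\xi^2}8-\frac{a_1^2}{16}\Bigr)\int\chi^2\,d\omega+O(\eps^3)\,\omega(B).
\]
The bracket equals $(3a_1^2-2\xi^2)/16$. Taking $g=e^{-y}$ in \eqref{eqn:an}, we find
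\[
a_1\le\frac12+\int_0^\infty\Bigl(y-\frac32\Bigr)^2e^{-2y}\,dy=\frac12+\frac58=\frac98 .
\]
Hence $3a_1^2\le243/64<9/2=2\xi^2$, and \eqref{eqn:drift:1} follows from \eqref{eqn:ball}.

In Case II, $\log|\zeta_{k+1}/\zeta_k|=\kappa\Lambda\phi-\frac12\kappa^2(\Lambda\phi)^2+O(\eps^3)$. Its integral over $B$ is
\[
\frac{\eps^2}2\langle(\Lambda\phi)^2\rangle\int\chi^2\,d\omega+O(\eps^3)\,\omega(B),
\]
which gives \eqref{eqn:drift:2}. The two trigonometric polynomials in \eqref{eqn:angle} have mean zero, so
\[
\int_B(\theta_{k+1}-\theta_k)\,d\omega=\eps^3\langle\phi\phi'\Lambda\phi\rangle\int\chi^3\,d\omega+O(\eps^4)\,\omega(B).
\]
We have $\Lambda\phi=a_1\cos t+\tau_Ba_2\sin2t$ and
\[
\phi\phi'=\frac{\tau_B}2\cos t-\frac12\sin2t+\frac{3\tau_B}2\cos3t+\sin4t .
\]
Thus $\langle\phi\phi'\Lambda\phi\rangle=\tau_B(a_1-a_2)/4$. Since $\xi=0$, we have $h_2(y)=h_1(\sqrt2\,y)$ for $y\ge0$. So $a_2=\sqrt2\,a_1>a_1$, and \eqref{eqn:drift:3} follows.
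\end{proof}

\section{Failure of the Jones--Wolff theorem}\label{sec:excess}

\begin{thm}\label{thm:excess}
For every sufficiently small $\beta>0$, there is a $\beta$-flat domain $\Omega\subset\He$ such that $\omega(E)=0$ for every Borel set $E$ with
\[
\dimH E<3+\frac{c\,\beta^2}{\log(1/\beta)} .
\]
\end{thm}

We use the domain of Case I, with $\eps_0$ a small absolute multiple of $\beta$. The main step is the analogue of the exponential decay in \cite[Section 9]{MayP26}.

\begin{lem}\label{lem:decay}
In Case I, set $v_k:=|\zeta_k|^{1/2}$ and $V_k:=\int v_k\,d\omega$. Then $V_k\le2r_k^\gamma$ for all $k\ge0$, where $\gamma=c\eps_0^2/\log(1/\eps_0)$.
\end{lem}

\begin{proof}
By \eqref{eqn:chart}, we may apply \eqref{eqn:drift:1} with $\varphi=v_j$ in each $B\in\cB_j$. Outside these balls $v_{j+1}=v_j$. Hence
\begin{equation}\label{eqn:gain}
V_j-V_{j+1}\ge c\eps_0^2\sum_{B\in\cB_j}v_j(p_B)\,\omega(B)\ge0 .
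\end{equation}

Let $n:=\lceil12\log_2(1/\eps_0)\rceil$ and $k\ge n$. By Lemma~\ref{lem:limit}(iv), the balls $11B$ with $B\in\cB_j$ and $k-n\le j\le k$ cover $\partial\Omega$. On such a ball, repeated use of Lemma~\ref{lem:limit}(i) gives $v_k\le e^{C\eps_0n}v_j\le Cv_j(p_B)$. By \eqref{eqn:ball} and \eqref{eqn:gain},
\[
V_{k+1}\le V_k\le C\sum_{j=k-n}^k\sum_{B\in\cB_j}v_j(p_B)\,\omega(B)\le C\eps_0^{-2}(V_{k-n}-V_{k+1}).
\]
Thus $V_{k+1}\le(1+c\eps_0^2)^{-1}V_{k-n}$. Since $V_0\le1$ and $V_k$ is nonincreasing, the lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:excess}]
By Lemma~\ref{lem:decay} and Markov's inequality, $\omega(\{|\zeta_k|>r_k^\gamma\})\le2r_k^{\gamma/2}$. By the Borel--Cantelli lemma, for $\omega$-a.e.\ $p$ we have $|\zeta_k(p)|\le r_k^\gamma$ for all large $k$. At such a point, Lemma~\ref{lem:limit}(ii) gives $\sup_{B(p,r)}U\le Cr^{1+\gamma}$ for small $r$.

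Let $s:=U^{1-\eta}$, which is superharmonic by Lemma~\ref{lem:almost}. Since $\eta=\eps_0^4\le\gamma/8$ for small $\eps_0$, we obtain, for $\omega$-a.e.\ $p$,
\begin{equation}\label{eqn:s}
\sup_{\Omega\cap B(p,r)}s\le r^{1+\gamma/2}\qquad\text{for all sufficiently small }r.
\end{equation}
By Lemma~\ref{lem:upper}, at these points $\omega(B(p,r))/r^{3+\gamma/2}$ stays bounded as $r\to0$. By the mass distribution principle, $\omega$ is absolutely continuous with respect to the Hausdorff measure of dimension $3+\gamma/2$.
\end{proof}

For the next result we use two known theorems. The first is that $\dimH\omega\le1$ for every planar domain with nonpolar boundary \cite{JonW88}. The second is that some NTA domain in $\R^3$ has $\dimH\omega>2$ \cite{Wol95,LewVV05}. By a sub-Laplacian we mean $\sum X_i^2$, where $(X_i)$ is a basis of the first layer of the Lie algebra.

\begin{cor}\label{cor:carnot}
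There is an absolute constant $\sigma>0$ such that, for every sub-Laplacian on a Carnot group $\G$ other than $\R$ and $\R^2$, some domain in $\G$ has $\dimH\omega\ge Q-1+\sigma$. In particular, \eqref{eqn:JW} holds if and only if $\G$ is $\R$ or $\R^2$.
\end{cor}

\begin{proof}
We first claim that, in both $\He$ and $\R^3$, there are a domain $\Omega$, a positive continuous superharmonic function $s$ in $\Omega$, a set $E\subset\partial\Omega$ with $\omega(E)>0$, and $\sigma>0$, such that
\[
\sup_{\Omega\cap B(p,r)}s\le r^{1+\sigma}\qquad\text{for each }p\in E\text{ and all sufficiently small }r.
\]
In $\He$ this is \eqref{eqn:s}, for one fixed value of $\eps_0$. In $\R^3$, take Wolff's domain. Since $\dimH\omega>2$, there are $\sigma>0$ and a set $E$ of positive measure at whose points $\omega(B(p,r))\le r^{2+2\sigma}$ for small $r$. By the exterior corkscrew condition, the proof of \eqref{eqn:lower} gives $r\sup_{B(p,r)}G\le C\omega(B(p,2r))$. So we can take $s=\min(G,1)$.

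If the first layer of $\G$ has dimension at least three, let $\pi:\G\to\R^3$ be the homomorphism sending $X_1,X_2,X_3$ to the coordinate fields and the other $X_i$ to zero. Otherwise $\G$ is nonabelian with two generators. Its quotient by the layers of degree at least three is then $\He$, and we let $\pi:\G\to\He$ send $X_1,X_2$ to $X,Y$. In both cases $\pi$ is open and $1$-Lipschitz, has connected fibers, and intertwines the sub-Laplacians.

It follows that $\pi^{-1}(\Omega)$ is a domain, and that $s\circ\pi$ is superharmonic in it. Since $\pi$ maps one diffusion to the other, the harmonic measure $\widetilde\omega$ of $\pi^{-1}(\Omega)$ projects to $\omega$. Thus $\widetilde\omega(\pi^{-1}(E))>0$. By Lemma~\ref{lem:upper}, for every $g\in\pi^{-1}(E)$ the ratio $\widetilde\omega(B(g,r))/r^{Q-1+\sigma}$ stays bounded as $r\to0$. Hence $\dimH\widetilde\omega\ge Q-1+\sigma$.

Finally, \eqref{eqn:JW} is trivial in $\R$. In $\R^2$ it is the Jones--Wolff theorem, after a linear change of variables.
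\end{proof}

\section{Dimension drop on intrinsic Lipschitz graphs}\label{sec:drop}

\begin{thm}\label{thm:drop}
For every sufficiently small $L>0$, there are a bounded function $\psi$ with intrinsic $L$-Lipschitz graph and a Borel subset $E$ of this graph such that the harmonic measure of $\Omega=\{y>\psi(x,z)\}$ satisfies
\[
\omega(\partial\Omega\setminus E)=0,\qquad \dimH E\le3-\frac{c\,L^2}{\log(1/L)} .
\]
\end{thm}

Throughout this section we are in Case II. We first check that the boundary is a graph.

\begin{lem}\label{lem:graph}
For each $k$, the function $m(\theta_k)$ has a positive lower bound on $\partial\Omega$. Moreover, if $\theta_0$ is small, then $\Omega=\{y>\psi(x,z)\}$, where $\psi$ is bounded and has an intrinsic $C\theta_0$-Lipschitz graph.
\end{lem}

\begin{proof}
Let $p\in\partial\Omega$. If $p$ lies in no ball of generation less than $k$, then $\zeta_k(p)=1$. Otherwise, let $B$ be the last such ball. Then $m(\theta_k(p))\ge\frac34m_B$ by Lemma~\ref{lem:expansion}, and $m_B\ge\eps_B\ge r_k^{1/8}$ by \eqref{eqn:r:eps}. This proves the first claim. In particular, $|\theta_k|<\theta_0$ on $\partial\Omega$.

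Let $p,p'\in\partial\Omega$ be distinct, and write $p^{-1}\cdot p'=(x,y,z)$. If $r_{k+1}\le d(p,p')<r_k$, Lemma~\ref{lem:limit}(ii) gives
\[
|y\cos\theta_k(p)-x\sin\theta_k(p)|\le C\eps_0r_k .
\]
If $d(p,p')\ge1$, then $|y|\le C\eps_0$ by \eqref{eqn:tail} with $k=0$. In both cases,
\[
|y|\le C\theta_0\,d(p,p')\le C\theta_0\bigl(|x|+|y|+|z|^{1/2}\bigr).
\]
Absorbing the term $|y|$, we get the inequality of Definition~\ref{defn:lip}. It implies that a line parallel to the $y$-axis meets $\partial\Omega$ at most once. Since $\{y>1\}\subset\Omega\subset\{y>-1\}$, it meets it exactly once, and $\Omega$ is the region above the graph.
\end{proof}

The next lemma is the heart of the proof. Although the amplitudes $\eps_B$ are not bounded below, the gradient grows exponentially at almost every point, along a sequence of scales.

\begin{lem}\label{lem:growth}
If $A$ is a sufficiently large absolute constant, then, with $\gamma=c\eps_0^2/\log(1/\eps_0)$,
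\[
\limsup_{k\to\infty}\frac{\log_2|\zeta_k(p)|}{k}\ge2\gamma\qquad\text{for $\omega$-a.e.\ }p.
\]
\end{lem}

\begin{proof}
Let $\varphi$ be a bounded Lipschitz function with $\inf\varphi>0$, and set $d\mu:=\varphi\,d\omega$. By \eqref{eqn:r:eps}, $r_B\le r_B^{1/2}\eps_B^4$. Hence there is $k_\varphi$ such that every ball $B$ of generation at least $k_\varphi$ satisfies the hypothesis of Lemma~\ref{lem:drift} and, by \eqref{eqn:ball}, $\mu(11B)\le C\mu(B)$.

In this proof, $\sum'$ is the sum over the balls $B\in\cB_j$ with $k_\varphi\le j<k$. The letter $K$ denotes finite constants which may depend on $\varphi$, $A$, and $\eps_0$, but not on $k$.

\smallskip
\emph{Step 1: the angle stays away from $\pm\theta_0$ on average.} Set $F:=m^{-6}$ on $(-\theta_0,\theta_0)$. Then
\[
F'(\theta)=12\,\theta\,\theta_0^{-2}m^{-7},\qquad |F''|\le C\theta_0^{-2}m^{-8}.
\]
Let $B\in\cB_j$ with $j\ge k_\varphi$. By Taylor's formula and Lemma~\ref{lem:expansion}, on $\partial\Omega\cap B$ we have
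\[
F(\theta_{j+1})-F(\theta_j)\le F'(\theta_B)(\theta_{j+1}-\theta_j)+C\theta_0^{-2}m_B^{-8}\eps_B^4 .
\]
We integrate, and use \eqref{eqn:drift:3} together with $\theta_B=\tau_B|\theta_B|$ and $\eps_B=\eps_0m_B^2$. This gives absolute constants $c_1$ and $C_1$ such that
\[
\int_B\bigl(F(\theta_{j+1})-F(\theta_j)\bigr)\,d\mu
\le\theta_0^{-2}\eps_0^3\Bigl(-c_1\frac{|\theta_B|}{m_B}+C_1\eps_0\Bigr)\mu(B).
\]
Since $|\theta_B|\ge\theta_0(1-m_B)=A\eps_0(1-m_B)$, the choice $A:=\max(1,C_1/c_1)$ makes the bracket at most $-c_1\theta_0(m_B^{-1}-2)$.

We sum over $B$ and $j$. The left-hand sides telescope, $F\ge0$, and $F(\theta_{k_\varphi})$ is bounded on $\partial\Omega$ by Lemma~\ref{lem:graph}. Therefore
\[
{\sum}'(m_B^{-1}-2)\,\mu(B)\le K .
\]
For $0<m\le1$ we have $m^{-1}\le2(m^{-1}-2)+4^5m^4$, as one sees by separating the cases $m\le1/4$ and $m>1/4$. Hence
\begin{equation}\label{eqn:recurrence}
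{\sum}'m_B^{-1}\mu(B)\le C\,{\sum}'m_B^4\,\mu(B)+K .
\end{equation}

\emph{Step 2: counting the scales.} Apply Lemma~\ref{lem:limit}(iv) at each scale $r_j\le\eps_0^8$ with $j<k$. A given ball $B$ is used for at most
\[
1+12\log_2(1/\eps_B)\le C\log(1/\eps_0)\,m_B^{-1}
\]
values of $j$. Since $\eps_B^{12}r_B\ge r_B^3$, balls of generation less than $k_\varphi$ are not used when $j\ge3k_\varphi$. Summing over $j$, we obtain
\begin{equation}\label{eqn:count}
k\,\mu(\partial\Omega)\le C\log(1/\eps_0)\,{\sum}'m_B^{-1}\mu(B)+K .
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eqn:drift:2}, \eqref{eqn:recurrence}, and \eqref{eqn:count},
\[
\int\log_2|\zeta_k|\,d\mu\ge c\eps_0^2\,{\sum}'m_B^4\,\mu(B)-K\ge2\gamma k\,\mu(\partial\Omega)-K,
\]
where $\gamma=c\eps_0^2/\log(1/\eps_0)$ does not depend on $\varphi$. By \eqref{eqn:tail}, the functions $k^{-1}\log_2|\zeta_k|$ are uniformly bounded. Fatou's lemma then shows that their upper limit $f$ satisfies
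\[
\int(f-2\gamma)\,\varphi\,d\omega\ge0 .
\]
The indicator of any Borel set is a limit in $L^1(\omega)$ of admissible functions $\varphi$. Hence $f\ge2\gamma$ almost everywhere.
\end{proof}

A covering argument finishes the proof.

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
Fix $A$ as in Lemma~\ref{lem:growth}. Take $\eps_0$ to be a small absolute multiple of $L$, so that $\partial\Omega$ is an intrinsic $L$-Lipschitz graph by Lemma~\ref{lem:graph}. By Lemma~\ref{lem:growth}, harmonic measure is carried by
\[
E:=\{p\in\partial\Omega:\ |\zeta_k(p)|\ge r_k^{-\gamma}\text{ for infinitely many }k\}.
\]

By Lemma~\ref{lem:almost}, $\nu:=\Delta\bigl(\max(U,0)^{1+2\eta}\bigr)$ is a positive Radon measure on $\He$. Let $p\in\partial\Omega$ and $|\zeta_k(p)|\ge r_k^{-\gamma}$. Lemma~\ref{lem:limit}(ii) gives $\sup_{B(p,r_k)}U\ge r_k^{1-\gamma}/2$. Since $\eta\le\gamma/4$ for small $\eps_0$, we deduce from \eqref{eqn:lower} that
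\[
\nu(B(p,2r_k))\ge c\,r_k^{2+(1-\gamma)(1+2\eta)}\ge c\,r_k^{3-\gamma/2}.
\]
Thus every point of $E$ is the center of arbitrarily small balls $B(p,r)$ with $r^{3-\gamma/2}\le C\nu(B(p,r))$. By the $5r$-covering lemma, every bounded subset of $E$ has finite Hausdorff measure of dimension $3-\gamma/2$. Therefore $\dimH E\le3-\gamma/2$.
\end{proof}

\begin{rmk}
We do not determine the largest dimension of harmonic measure in $\He$, nor its smallest dimension on intrinsic Lipschitz graphs. The logarithms in Theorems~\ref{thm:excess} and~\ref{thm:drop} come from the separation between the scales of overlapping waves, and we do not know whether they are necessary.
\end{rmk}

\section*{Disclosure of AI assistance}

This paper, including its proofs, was written by an AI system. It has not been refereed.

\end{document}
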